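\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{fact}{Fact}

\newcommand{\Thr}{\textsc{Threshold}}
\newcommand{\Any}{\textsc{Any}}
\newcommand{\NP}{\textsc{NP}}
\newcommand{\PS}{\textsc{PSpace}}
\newcommand{\EXP}{\textsc{ExpTime}}
\newcommand{\Depth}{\textsc{Depth}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\unsat}{\operatorname{unsat}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\refu}{\operatorname{ref}}
\newcommand{\side}{\mathsf{side}}
\newcommand{\bet}{\mathsf{bet}}
\newcommand{\audit}{\mathsf{audit}}
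\newcommand{\claim}{\mathsf{claim}}
\newcommand{\quit}{\mathsf{quit}}

\title{On the Complexity of Approximating Optimal\\ Correlated Equilibria in Extensive-Form Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $\eps>0$, an $\eps$-approximate normal-form correlated equilibrium (NFCE) of an extensive-form game can be found in polynomial time. We prove that approximating the \emph{best} NFCE within a small constant is \PS-complete. Hardness holds for two players, without chance nodes, on trees of depth four. It is even hard to distinguish games with an exact NFCE giving both players almost $1$ from games in which every $\eps$-NFCE gives both almost $0$.

We then classify the problem at finer precision. At precision $1/T$ it is complete for exponential-size circuits of depth polynomial in $T$. In particular, it stays \PS-complete at inverse-polynomial precision and becomes \EXP-complete at inverse-exponential precision.

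These results strengthen the \PS-hardness theorem of Cheval, Horn, Paul and Shirmohammadi and its recently reported improvement to \EXP-hardness, which are stated for exact equilibria. For the exact problem, we show that two players without chance nodes already give \EXP-completeness at depth three, whereas depth two is in \NP.
\end{abstract}

\section{Introduction}

In a correlated equilibrium~\cite{Aum74}, a mediator draws a strategy profile and privately tells each player their own part, and no player gains by disobeying. In an extensive-form game, the version in which each player learns a whole strategy before play begins is called a \emph{normal-form correlated equilibrium} (NFCE). These equilibria form a polytope, but its dimension is exponential in the size of the tree. Two computational problems arise:
\begin{itemize}
\item[] (\Any) find an NFCE;
\item[] (\Thr) decide whether some NFCE has value at least a given number.
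\end{itemize}

Linear programming solves \Thr{} in exponential time. Von Stengel and Forges~\cite{vSF08} proved it \NP-hard for two players without chance nodes. Cheval, Horn, Paul and Shirmohammadi~\cite{CHPS25} proved it \PS-hard, using a chance node and an unbounded number of players. They asked whether the problem lies in \PS, whether their bound survives without chance or with a fixed number of players, and whether two-player games without chance can force exponential support. In a later paper~\cite{CHPS26}, they report that a follow-up work~\cite{Horn26} raises the bound to \EXP-hardness. We know that work only through this citation, and we do not know which classes of games it covers.

Approximation changes the \Any{} problem completely: for constant $\eps$, an $\eps$-NFCE can be computed in polynomial time~\cite{PR24,DDFG24}. It is natural to ask whether it also helps with \Thr. The reduction of~\cite{CHPS25} does not decide this, because a false formula may fail on a single assignment, which costs the mediator an exponentially small amount.

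\paragraph{Our contributions.}
Let payoffs and values lie in $[0,1]$, and let $N$ be the size of the input. The problem $\eps$-\Thr{} asks to distinguish games in which some NFCE has value at least $\lambda$ from games in which no $\eps$-NFCE has value at least $\lambda-\eps$. The \emph{depth} of a game is the largest number of moves in a play. Our main result determines the complexity at constant precision.

\begin{theorem}\label{thm:const}
For every $\delta\in(0,1/2)$ there is a constant $\eps>0$ for which the following cases are \PS-hard to distinguish, in two-player games of depth four without chance nodes:
\begin{itemize}
\item[] \emph{(Yes)} some exact NFCE gives both players at least $1-\delta$;
\item[] \emph{(No)} no $\eps$-NFCE gives either player more than $\delta$.
\end{itemize}
For every constant $\eps>0$, the problem $\eps$-\Thr{} is in \PS, with chance nodes and any number of players. It is therefore \PS-complete for all sufficiently small constants $\eps$.
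\end{theorem}

For finer precision, let $\Depth(T)$ be the class decided by polynomial-space uniform circuits of depth $T(n^{O(1)})$. Section~\ref{sec:prelim} gives the definition and the mild regularity conditions that make $T$ a \emph{precision function}.

\begin{theorem}\label{thm:range}
For every precision function $T$, the problem $(1/T(N))$-\Thr{} is complete for $\Depth(T)$. Membership holds for all games, and hardness holds for the games and the gap of Theorem~\ref{thm:const}. In particular, the problem is \PS-complete for $\eps=1/N$ and \EXP-complete for $\eps=2^{-N}$.
\end{theorem}

For exact equilibria we find the least depth at which the problem is \EXP-hard, unless $\NP=\EXP$. We claim no priority over~\cite{Horn26} for exact \EXP-hardness itself.

\begin{theorem}\label{thm:exact}
\Thr{} is \EXP-complete for two-player games of depth three without chance nodes. For every $\delta\in(0,1/2)$, this holds under the promise that either some NFCE gives both players at least $1-\delta$, or all NFCEs lead to one and the same leaf, where both get at most $\delta$. For two-player games of depth two without chance nodes, \Thr{} is in \NP.
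\end{theorem}

Every game has an NFCE of polynomial support and bit size~\cite{CHPS26}. Good equilibria need not be so small, even approximately.

\begin{theorem}\label{thm:support}
For every $\delta\in(0,1/2)$ there are $\eps>0$ and two families of two-player games without chance nodes, of size $n^{O(1)}$, each with an NFCE giving both players at least $1-\delta$, such that:
\begin{enumerate}
\item[(a)] in the first family, every $\eps$-NFCE giving some player more than $\delta$ has support size at least $2^n$;
\item[(b)] in the second, which has depth three, every NFCE giving some player more than $\delta$ has support size at least $2^n$ and gives some profile a positive probability of at most $2^{-2^n}$.
\end{enumerate}
\end{theorem}

Together, these theorems answer the three questions of~\cite{CHPS25} recalled above. Table~\ref{tab:results} summarizes the classification.

\begin{table}[t]
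\centering
\begin{tabular}{llcl}
\toprule
Precision & Complexity & Depth of hard games & \\
\midrule
small constant & \PS-complete & 4 & Theorem~\ref{thm:const}\\
$1/N$ & \PS-complete & 4 & Theorem~\ref{thm:range}\\
$1/T(N)$ & $\Depth(T)$-complete & 4 & Theorem~\ref{thm:range}\\
$2^{-N}$ & \EXP-complete & 4 & Theorem~\ref{thm:range}\\
exact & \EXP-complete & 3 & Theorem~\ref{thm:exact}\\
\bottomrule
\end{tabular}
\caption{The \Thr{} problem for NFCE. All lower bounds use two players and no chance nodes. All upper bounds allow chance nodes and any number of players.}
\label{tab:results}
\end{table}

\paragraph{More related work.}
The \Any{} problem is in PPAD, and is PPAD-hard under certain quadratic support bounds~\cite{CHPS26}. In polytope games it is PPAD-hard under every polynomial support bound~\cite{ADF26}. Hardness of approximating the best equilibrium is known for Nash equilibria of bimatrix games~\cite{BKW15} and for coarse correlated equilibria of succinct games~\cite{BL15}.

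We borrow several ideas. Enforcing ignorance by offering a fair bet comes from the Doubt gadget of~\cite{CHPS25}. The default equilibrium follows~\cite{GZ89,CS08}, jointly controlled lotteries are from~\cite{AM95}, and the clause-versus-variable test is from~\cite{FRS94}. The no-signaling game in Section~\ref{sec:const} is that of Ito, Kobayashi and Matsumoto~\cite{IKM09}. Our upper bound follows the parallel-approximation approach that Ito~\cite{Ito10} used for such games. The main new ingredients are an audit gadget that replaces the chance node, and the use of expanders to enforce no-signaling conditions with a constant number of bets.

\paragraph{Paper outline.}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:reduction} presents the reduction behind all our lower bounds. Sections~\ref{sec:const} to~\ref{sec:exact} derive the theorems. The appendices prove the intermediate statements and state the published results that we use.

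\section{Extensive-Form Games and Approximate Equilibria}\label{sec:prelim}

A game is an explicitly given finite tree with information sets, perfect recall, and rational payoffs and chance probabilities. A pure strategy selects an action at each information set of its player. We write $\Sigma_i$ for the pure strategies of player $i$ and $\Sigma$ for the pure profiles, so that $|\Sigma|\le 2^N$. The expected payoff of player $i$ under $\sigma\in\Sigma$ is $u_i(\sigma)$. The \emph{value} is the expectation of a given linear function $\omega$ of the payoffs. Our lower bounds use the average of the two payoffs, which is social welfare up to scaling.

\paragraph{Equilibria.}
A \emph{correlation plan} is a distribution $\mu$ on $\Sigma$. A \emph{deviation rule} for player $i$ is a map $\xi:\Sigma_i\to\Sigma_i$. The plan $\mu$ is an \emph{$\eps$-NFCE} if, for every player $i$ and rule $\xi$,
\[
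\E_{\sigma\sim\mu}\big[u_i(\xi(\sigma_i),\sigma_{-i})-u_i(\sigma)\big]\le\eps .
\]
Randomized rules then satisfy the same bound. This is the notion computed in~\cite{PR24,DDFG24}. An NFCE is a $0$-NFCE.

\paragraph{Distances.}
For random variables $X,Y$, let $\Delta(X,Y)$ be the total variation distance between their laws. It does not increase when the same random map is applied to both. A function with values in an interval of length $r$ has expectations differing by at most $r\Delta(X,Y)$. Some coupling makes $X$ and $Y$ differ with probability exactly $\Delta(X,Y)$. The letter $U$ always denotes a fresh uniform sample from the relevant set.

\paragraph{Complexity classes.}
A \emph{precision function} is a nondecreasing $T:\mathbb N\to\mathbb N$, computable in binary in time $n^{O(1)}$, with $T(2)\ge2$ and $T(n^2)\ge T(n)^2$ for $n\ge2$. Examples are $n$, $n^{\lceil\log_2 n\rceil}$ and $2^n$. The conditions ensure that any fixed polynomial in $n$ and $T(n^a)$ is at most $T(n^{a'})$ for some constant $a'$ and all $n\ge2$.

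The class $\Depth(T)$ consists of the languages decided by bounded fan-in Boolean circuits of depth $T(n^{O(1)})$ that a polynomial-space machine can print. Such circuits have size $2^{n^{O(1)}}$. The class is \PS{} for $T(n)=n$~\cite{Bor77}, and \EXP{} for $T(n)=2^n$. A promise problem belongs to a class if a language of that class separates its two cases.

\section{Two Players without Chance Can Enforce Balance}\label{sec:reduction}

All our lower bounds pass through the following problem.

\begin{definition}
A \emph{balance instance with $d$ pairs} consists of circuits describing a nonempty set $V\subseteq\{0,1\}^n$ of \emph{states} and maps $f_1,g_1,\dots,f_d,g_d:\{0,1\}^n\to\{0,1\}^n$. The \emph{imbalance} of a random state $v\in V$ is
\[
\sum_{b=1}^d\Delta\big(f_b(v),g_b(v)\big).
\]
A distribution on $V$ is \emph{balanced} if its imbalance is $0$.
\end{definition}

We pad strings to a common length without further mention.

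\begin{example}\label{ex:counter}
Take the states $(c,a)$ with $0\le c<2^n$ and $a\in\{0,1\}$. The first pair compares $(c,a)$ with $(c,1-a)$. It forces $a$ to be a fair coin independent of $c$. The second pair compares $c$ with $c'$, where $c'=c+1$ if $a=1$ and $c<2^n-1$, and $c'=0$ otherwise. It then forces $\Pr[c=i+1]=\Pr[c=i]/2$ for all $i<2^n-1$. There is exactly one balanced distribution. It has full support and gives some state probability at most $2^{-2^n}$.
\end{example}

\begin{proposition}\label{prop:main}
For all $d\ge1$ and $\delta\in(0,1/2)$ there are constants $\eps_0,C>0$ and a polynomial-time map from balance instances with $d$ pairs to two-player games of depth four, without chance nodes and with payoffs in $[0,1]$, such that:
\begin{enumerate}
\item[(i)] if there is a balanced distribution, then some NFCE gives both players at least $1-\delta$;
\item[(ii)] if $\eps\le\eps_0$ and an $\eps$-NFCE $\mu$ gives some player more than $\delta$, then some distribution on at most $|\supp\mu|+1$ states has imbalance at most $C\eps$.
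\end{enumerate}
\end{proposition}

The constant $C$ does not depend on the size of the circuits. The construction has three steps, whose proofs are in Appendix~\ref{app:reduction}.

\subsection{From circuits to formulas}

Put $B=\{0,\dots,d\}$ and $D=d+1$. A \emph{coupling instance} is a family $\varphi=(\varphi_b)_{b\in B}$ of CNF formulas over two disjoint sets of variables $X^0$ and $X^1$. Each $\varphi_b$ is a list of $M$ nonempty clauses $C_{b,1},\dots,C_{b,M}$. Let $\unsat_b(x^0,x^1)$ be the fraction of them violated by the assignment $(x^0,x^1)$. An \emph{$\eta$-coupling} is a random triple $(b,x^0,x^1)$ with
\[
\E\,\unsat_b(x^0,x^1)\le\eta
\qquad\text{and}\qquad
\Delta\big((x^s,b),(x^s,U)\big)\le\eta\quad\text{for }s=0,1 .
\]
In a $0$-coupling, a uniformly random formula is satisfied, yet neither half of the assignment says anything about which formula it is.

\begin{lemma}\label{lem:formulas}
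Fix $d$. From a balance instance one can compute a coupling instance in polynomial time such that:
\begin{enumerate}
\item[(i)] a balanced distribution yields a $0$-coupling;
\item[(ii)] there is a map $\dec$ from assignments of $X^0$ to states such that, in every $\eta$-coupling, $\dec(x^0)$ has imbalance at most $c_d\eta$, where $c_d$ depends only on $d$.
\end{enumerate}
\end{lemma}

\subsection{From formulas to games}

In the game $H_\varphi$, the mediator is meant to give Player~1 one half of the assignment. Player~2 is meant to get the formula and one true literal from each clause. Player~1 first chooses one of
\[
\side(s)\ \ (s\in\{0,1\}),\qquad \bet(b')\ \ (b'\in B),\qquad \audit(u)\ \ (u\in\mathbb Z_{2M}).
\]
Without seeing this move, Player~2 chooses one of
\[
\claim(b,\ell,u')\ \ (b\in B,\ \ell\text{ a literal over }X^0\cup X^1,\ u'\in\mathbb Z_{2M}),\qquad \bet(s')\ \ (s'\in\{0,1\}).
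\]
The two moves select a gadget. Each player always remembers their own first move. Below, $[\,\cdot\,]$ denotes the indicator of a condition.

\paragraph{(1) Claim gadget: $\side(s)$ against $\claim(b,\ell,u')$.}
If the variable of $\ell$ is not in $X^s$, the payoffs are $(0,0)$. Otherwise Player~1 is told only this variable and gives it a truth value. The payoffs are $(0,0)$ if this makes $\ell$ true, and $(-1,-1)$ if not.

\paragraph{(2) Bet gadgets.}
The move $\bet(b')$ against $\claim(b,\ell,u')$ pays $(D[b=b']-1,\,-D)$. The move $\side(s)$ against $\bet(s')$ pays $(-2,\,2[s=s']-1)$. A bet or audit of Player~1 against a bet of Player~2 pays $(-1,-1)$.

\paragraph{(3) Audit gadget: $\audit(u)$ against $\claim(b,\ell,u')$.}
Let $j\in\{1,\dots,2M\}$ be congruent to $u+u'$ modulo $2M$. If $j\le M$, then Player~2 is told $j$ and picks a literal of $C_{b,j}$, which is shown to Player~1. If $j>M$, then Player~1 is shown $\ell$. Player~1 sees only the literal, and in particular does not learn which case occurred. Player~1 may then \emph{flag} it or pass. Flagging pays Player~1 the amount $+1$ if $j\le M$ and $-1$ if $j>M$, and passing pays $0$. Player~2 gets $-2$.

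\medskip
The game has polynomial size, perfect recall, depth four and no chance nodes. Its payoffs lie in $[-D,D]$. Call a profile \emph{good} if it leads to a leaf with payoffs $(0,0)$. At every other leaf the payoffs sum to at most $-1$. A plan is \emph{$\eta$-stable} if it is supported on good profiles and no deviation rule gives its player an expected payoff above $\eta$.

A strategy $\alpha$ of Player~1 that starts with $\side(s)$ determines a side $s(\alpha)=s$ and an assignment $x(\alpha)$ of $X^s$. We say that $\alpha$ \emph{refutes} the literals over $X^s$ that are false under $x(\alpha)$. A strategy $\beta$ of Player~2 that starts with a claim determines $b(\beta)$, $\ell(\beta)$ and \emph{witnesses} $w_j(\beta)\in C_{b(\beta),j}$ for $j\le M$. The profile $(\alpha,\beta)$ is good exactly when both strategies have these forms and $\alpha$ does not refute $\ell(\beta)$.

A good play tests a single literal, and the mediator chooses that literal. This is the difficulty in removing the chance node. The audit forces the tested literal to look like a random witness to Player~1. It uses a lottery, but only after Player~1 has deviated, and the deviator can make that lottery fair alone.

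\begin{lemma}\label{lem:game}
\begin{enumerate}
\item[(i)] A $0$-coupling yields a $0$-stable plan of $H_\varphi$.
\item[(ii)] An $\eta$-stable plan $\mu$ yields a $5\eta$-coupling in which $x^0$ takes at most $|\supp\mu|+1$ values. If $\eta=0$, then $x^0$ has the law of $x(\alpha)$ under $\mu$ conditioned on $s(\alpha)=0$.
\end{enumerate}
\end{lemma}

\subsection{Widening the gap}

Let $K\ge2$ bound the absolute payoffs; here $K=D$. Put $L=\lceil K/\delta\rceil$ and $\Lambda=L+1+K$. Give both players an extra first move $\quit$. If exactly one player quits, that player gets $0$ and the other gets $-L-1$. If both quit, both get $-L$. Finally, replace every payoff $z$ by $(z+L+1)/\Lambda\in[0,1]$, and call the resulting game $G$. Good profiles now pay each player at least $1-\delta$, and quitting together pays each $1/\Lambda\le\delta/2$.

\begin{lemma}\label{lem:quit}
\begin{enumerate}
\item[(i)] Every $0$-stable plan is an NFCE of $G$.
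\item[(ii)] Let $\mu$ be an $\eps$-NFCE of $G$ giving probability $p$ to the good profiles. With probability at least $1-2\Lambda\eps$, the profile is good or both players quit. If $p>0$, then $\mu$ conditioned on the good profiles is $\big((4K+1)\Lambda\eps/p\big)$-stable.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Part (i) combines the first parts of the three lemmas. For (ii), put $\eps_0=\delta/(8\Lambda)$. Each payoff under $\mu$ is at most $\delta/2+p+2\Lambda\eps$, so a payoff above $\delta$ forces $p>\delta/4$. The second parts of Lemmas~\ref{lem:quit}, \ref{lem:game} and~\ref{lem:formulas} then give the claim with $C=20c_d(4K+1)\Lambda/\delta$.
\end{proof}

\section{The \Thr{} Problem at Constant Precision is \PS-complete}\label{sec:const}

We need hard balance instances with a constant number of pairs and a constant gap. Encoding a computation step by step does not work, since the mediator could cheat at a single step. We start instead from a two-prover proof for \PS{} that is sound against no-signaling provers. No-signaling means that a long random string stays uniform given one prover's question and answer. Four pairs suffice to test such a condition.

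For $m\ge0$, identify $\{0,1\}^{2m}$ with $\mathbb Z_{2^m}^2$. Let $\pi_1,\dots,\pi_4$ be the permutations that send $(x,y)$ to
\[
(x,x+y),\qquad (x,x+y+1),\qquad (x+y,y),\qquad (x+y+1,y).
\]

\begin{lemma}\label{lem:expander}
Let $W,Y$ be finitely supported random variables, where $Y$ is a bit string whose length is even and determined by $W$. Let $U$ be a uniform string of that length. Then
\[
\Delta\big((W,Y),(W,U)\big)\le 30\sum_{j=1}^4\Delta\big((W,Y),(W,\pi_j(Y))\big).
\]
\end{lemma}

Three such tests, and one pair for the verifier's decision, give the following.

\begin{proposition}\label{prop:pspace}
Given a balance instance with $13$ pairs, it is \PS-hard to distinguish the case where a balanced distribution exists from the case where every distribution has imbalance at least $1/480$.
\end{proposition}

The matching algorithm runs multiplicative weights on the set of all pure profiles. The number of rounds is logarithmic in the size of this set, and each round parallelizes.

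\begin{proposition}\label{prop:upper}
Let $\eps=1/T(N)$, where $T(N)$ is a positive integer computable in binary in time $N^{O(1)}$. Then $\eps$-\Thr{} is decided by polynomial-space uniform circuits of depth $N^{O(1)}/\eps^2$, for games with chance nodes and any number of players.
\end{proposition}

Appendices~\ref{app:pspace} and~\ref{app:range} prove these three statements.

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Apply Proposition~\ref{prop:main} with $d=13$ to the instances of Proposition~\ref{prop:pspace}, and choose $\eps\le\eps_0$ with $C\eps<1/480$. This proves the first assertion. Taking $\delta=1/3$ and $\lambda=2/3$ gives hardness of $\eps$-\Thr{} for all small enough $\eps$. For membership, apply Proposition~\ref{prop:upper} with $T=\lceil1/\eps\rceil$. The circuits have polynomial depth, so the problem is in \PS.
\end{proof}

\section{The \Thr{} Problem at Precision $1/T$ is $\Depth(T)$-complete}\label{sec:range}

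At finer precision we can afford to follow a computation step by step. We take a public-coin verifier with polynomial space, and restart it whenever it accepts. One pair makes its coins fair and another makes the distribution of its configuration stationary. If it rejects with constant probability within $\tau$ steps, then avoiding rejection costs imbalance $\Omega(1/\tau)$. Appendix~\ref{app:range} gives the details.

\begin{proposition}\label{prop:depth}
Let $T$ be a precision function and $\mathcal L\in\Depth(T)$. There are a constant $a$ and a polynomial-time map from words of length $n\ge2$ to balance instances with two pairs, with the following properties. Words in $\mathcal L$ yield instances with a balanced distribution. Other words yield instances in which every distribution has imbalance at least $1/T(n^a)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Membership is Proposition~\ref{prop:upper}. For hardness, compose Proposition~\ref{prop:depth} with Proposition~\ref{prop:main} for $d=2$. Repeating all clauses equally often enlarges the game and changes none of the constants. We may therefore assume $N\ge n^{a'}$ for any constant $a'$. For $a'$ large enough, $\eps=1/T(N)$ satisfies $\eps\le\min(\eps_0,1/4)$ and $C\eps<1/T(n^a)$. The two cases then become (Yes) and (No).
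\end{proof}

\section{The Exact \Thr{} Problem is \EXP-complete at Depth Three}\label{sec:exact}

For exact equilibria a shorter audit suffices. Define $H'_\varphi$ like $H_\varphi$, with two changes. Claims have the form $\claim(b,\ell)$. Audits have the form $\audit(j,\ell')$, with $j\le M$ and $\ell'$ a literal, and use the following gadget.

\paragraph{($3'$) Short audit gadget: $\audit(j,\ell')$ against $\claim(b,\ell)$.}
Player~2 is told $j$ but not $\ell'$, and picks a literal $w\in C_{b,j}$. The payoffs are $([w=\ell']-M[\ell=\ell'],\,-2)$.

\medskip
This game has depth three. Good profiles, witnesses and stability are defined as before, and we take $K=\max(M,D)$.

\begin{lemma}\label{lem:three}
Lemma~\ref{lem:game} with $\eta=0$, and Lemma~\ref{lem:quit}, also hold for $H'_\varphi$.
\end{lemma}

\begin{lemma}\label{lem:two}
\Thr{} is in \NP{} for two-player games of depth two without chance nodes.
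\end{lemma}

Both lemmas are proved in Appendix~\ref{app:exact}.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The NFCEs are the solutions of a linear program of exponential size, which gives membership in \EXP. For hardness, apply Proposition~\ref{prop:depth} with $T(n)=2^n$ and Lemma~\ref{lem:formulas}. Build $H'_\varphi$ and add the quitting moves. A balanced distribution yields an NFCE giving both players at least $1-\delta$. If there is no balanced distribution, then there is no $0$-stable plan. Lemma~\ref{lem:quit} with $\eps=0$ then shows that both players quit in every NFCE. The last assertion is Lemma~\ref{lem:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
For (a), apply Proposition~\ref{prop:main} to $V=\{0,1\}^{2n}$ with the four pairs $(v,\pi_j(v))$, and choose $\eps\le\eps_0$ with $C\eps<1/60$. The uniform distribution is balanced. By Lemma~\ref{lem:expander}, a distribution of imbalance below $1/60$ is at distance below $1/2$ from uniform. It thus uses more than $2^{2n-1}$ states, and so $|\supp\mu|\ge2^{2n-1}\ge2^n$.

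For (b), apply the depth-three construction to Example~\ref{ex:counter}. An NFCE giving some player more than $\delta$ gives positive probability to good profiles. Conditioned on a good profile with $s(\alpha)=0$, the state $\dec(x(\alpha))$ has the unique balanced distribution. Both claims follow, since conditioning only increases the probabilities of the profiles that remain.
\end{proof}

\section{Discussion and Open Questions}

At constant precision, finding some NFCE takes polynomial time, while finding one of non-negligible value is \PS-hard. The gap between \PS{} and \EXP{} is governed by precision alone. The number of players and the presence of chance do not affect the classification.

Our games all have an obvious equilibrium, in which both players quit. They therefore say nothing about the \Any{} problem, and the following question remains open.
\begin{itemize}
\item Is it PPAD-hard to find an NFCE of an extensive-form game when the support may have any polynomial size?
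\end{itemize}
We have not optimized the constant in Theorem~\ref{thm:const}, and its proof uses a fourth move.
\begin{itemize}
\item For which constants $\eps$ is $\eps$-\Thr{} \PS-hard?
\item Does hardness at constant precision hold at depth three, for two players without chance nodes?
\end{itemize}

\appendix

\section{Correctness of the Reduction}\label{app:reduction}

\subsection{From circuits to formulas}

Distances between strings are relative Hamming distances.

\begin{fact}[Codes~\cite{Jus72}]
There are a constant $\rho>0$ and linear codes $E:\{0,1\}^n\to\{0,1\}^{n'}$ of distance at least $\rho$, whose generator matrices are computable in time $n^{O(1)}$.
\end{fact}

\begin{fact}[PCPs of proximity~\cite{BGHSV06,Din07}]\label{fact:pcpp}
There are a constant $\gamma\in(0,1]$ and a polynomial-time algorithm with the following property. Given a circuit with input variables $Z$ that accepts a nonempty set $S$, it outputs a CNF formula $\psi$ over variables $X\supseteq Z$. Every $z\in S$ extends to a satisfying assignment of $\psi$. Every assignment $x$ violates a fraction $\unsat_\psi(x)\ge\gamma\cdot\operatorname{dist}(x|_Z,S)$ of the clauses.
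\end{fact}

Fact~\ref{fact:pcpp} is the assignment tester of~\cite[Section~9]{Din07}, with each constant-size constraint written as a bounded number of clauses.

\begin{proof}[Proof of Lemma~\ref{lem:formulas}]
Let $f_0$ and $g_0$ be the identity. For $v\in V$, let $z(v)$ consist of the $2D$ blocks $F_b=E(f_b(v))$ and $G_b=E(g_b(v))$, for $b\in B$. A circuit of polynomial size recognizes $S=\{z(v):v\in V\}$: it recovers $v$ from $F_0$ by linear algebra, tests $v\in V$, and recomputes $z(v)$. Let $\psi$ be the formula given by Fact~\ref{fact:pcpp}, and let $X^0,X^1$ be two copies of its variables. Define
\[
\varphi_b=\psi(x^0)\ \wedge\ \psi(x^1)\ \wedge\ \big(F_b(x^0)=G_b(x^1)\big).
\]
The equality is written with two clauses per position. We repeat clauses so that the three parts have the same number of clauses.

(i) Fix a satisfying extension of $z(v)$ for each state $v$. Draw $b$ uniformly. Then draw states $v^0,v^1$, each with the balanced distribution, such that $f_b(v^0)=g_b(v^1)$. This is possible because the two sides have the same law. Let $x^s$ be the extension of $z(v^s)$. Then $\varphi_b$ holds, and the law of $x^s$ given $b$ does not depend on $b$.

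(ii) Let $\dec(x)$ be a state $v$ for which $z(v)$ is closest to $x|_Z$, and put $v^s=\dec(x^s)$. Each block of $x^s$ is within distance $(2D/\gamma)\unsat_\psi(x^s)$ of the same block of $z(v^s)$. The distance between $F_b(x^0)$ and $G_b(x^1)$ is twice the fraction of violated equality clauses. If $f_b(v^0)\ne g_b(v^1)$, the triangle inequality therefore gives
\[
\rho\le\frac{6D}{\gamma}\,\unsat_b(x^0,x^1).
\]
In an $\eta$-coupling, this event has probability at most $\kappa\eta$, where $\kappa=6D/(\gamma\rho)$. Replacing $b$ by an independent uniform index costs $\eta$ on each side, so
\[
\Delta\big((U,f_U(v^0)),(U,g_U(v^1))\big)\le(\kappa+2)\eta .
\]
The left side is the average over $b\in B$ of $e_b=\Delta(f_b(v^0),g_b(v^1))$. Since $\Delta(g_b(v^1),g_b(v^0))\le\Delta(v^1,v^0)=e_0$, the imbalance of $v^0$ is at most
\[
\sum_{b=1}^d(e_b+e_0)\le dD(\kappa+2)\eta .\qedhere
\]
\end{proof}

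\subsection{From formulas to games}

\begin{proof}[Proof of Lemma~\ref{lem:game}(i)]
Draw $(b,x^0,x^1)$ from the $0$-coupling, and let $w_j$ be the first true literal of $C_{b,j}$. Draw $s\in\{0,1\}$, $j^*\in\{1,\dots,M\}$ and $u'\in\mathbb Z_{2M}$ uniformly and independently of everything else. Recommend to Player~1 the strategy $\alpha$ that plays $\side(s)$ and answers according to $x^s$. Recommend to Player~2 the strategy $\beta$ that plays $\claim(b,w_{j^*},u')$ and has witnesses $w_1,\dots,w_M$. At information sets excluded by a player's own first move, recommend a fixed action. Every such profile is good.

Player~2 gets at most $0$ from any claim. Since $s$ is uniform given $\beta$, any bet of Player~2 has conditional expectation $0$.

Player~1 gets at most $0$ from any strategy starting with a side. Since $b$ is uniform given $\alpha=(s,x^s)$, any bet of Player~1 has conditional expectation $0$. Suppose Player~1 plays $\audit(u)$ and flags a set $F$ of literals. The index $j\equiv u+u'$ is uniform and independent of $(\alpha,w_1,\dots,w_M,j^*)$. The conditional expected payoff is thus
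\[
\frac1{2M}\sum_{j=1}^M\Pr[w_j\in F\mid\alpha]-\frac12\Pr[w_{j^*}\in F\mid\alpha].
\]
This equals $0$, because $j^*$ is uniform and independent of $(\alpha,w_1,\dots,w_M)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:game}(ii)]
Let $(\alpha,\beta)\sim\mu$, $s=s(\alpha)$ and $b=b(\beta)$. Let $\refu(\alpha,\beta)$ be the fraction of $j\le M$ such that $\alpha$ refutes $w_j(\beta)$. We first show that
\begin{equation}\label{eq:three}
\Delta\big((\alpha,b),(\alpha,U)\big)\le\eta,\qquad
\Delta\big((\beta,s),(\beta,U)\big)\le\frac\eta2,\qquad
\E\,\refu(\alpha,\beta)\le2\eta .
\end{equation}
Given $\alpha$, betting on the most likely formula pays $D\max_{b'}\Pr[b=b'\mid\alpha]-1$. This is at least
\[
\sum_{b'\in B}\max\big(0,\ \Pr[b=b'\mid\alpha]-1/D\big),
\]
which is the conditional distance of $b$ from uniform. Averaging gives the first bound. Given $\beta$, betting on the more likely side pays exactly twice the conditional distance of $s$ from uniform, which gives the second.

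For the third, let Player~1 play $\audit(u)$ with $u$ uniform and flag exactly the literals refuted by $\alpha$. Whatever $\beta$ is, the index $j$ is uniform. The literal $\ell(\beta)$ is never flagged, because the profile is good. So this rule pays $\frac12\E\,\refu(\alpha,\beta)$, which must be at most $\eta$.

We now build the coupling. Draw $\beta$ from $\mu$. For each $t\in\{0,1\}$, draw $\alpha^t$ from the law of $\alpha$ given $\beta$ and $s=t$. If that condition has probability zero, let $\alpha^t$ be a fixed strategy starting with $\side(t)$. Output $(b,x^0,x^1)$ with $x^t=x(\alpha^t)$. Clearly $x^0$ takes at most $|\supp\mu|+1$ values.

Let $s^*$ be an independent fair bit, and put $\alpha^*=\alpha^{s^*}$. The same random map produces $(\alpha^*,\beta)$ from $(\beta,s^*)$ and $(\alpha,\beta)$ from $(\beta,s)$. Hence
\begin{equation}\label{eq:star}
\Delta\big((\alpha^*,\beta),(\alpha,\beta)\big)\le\eta/2 .
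\end{equation}
If $(x^0,x^1)$ violates $C_{b,j}$, then $\alpha^0$ or $\alpha^1$ refutes $w_j(\beta)$. Therefore
\[
\E\,\unsat_b(x^0,x^1)\le\E\,\refu(\alpha^0,\beta)+\E\,\refu(\alpha^1,\beta)=2\,\E\,\refu(\alpha^*,\beta)\le2(2\eta+\eta/2)=5\eta .
\]
By~\eqref{eq:three} and two uses of~\eqref{eq:star}, we have $\Delta((\alpha^*,b),(\alpha^*,U))\le2\eta$. As $\alpha^*$ reveals $s^*$, this distance is the average of $\Delta((\alpha^t,b),(\alpha^t,U))$ over $t=0,1$. Each of the two is thus at most $4\eta$, and we have a $5\eta$-coupling. If $\eta=0$, then $\alpha^*$ and $\alpha$ have the same law, which gives the last assertion.
\end{proof}

\subsection{Widening the gap}

\begin{proof}[Proof of Lemma~\ref{lem:quit}]
We use the payoffs before rescaling. For (i), the only new deviation is to quit against a player who does not, and it pays $0$.

For (ii), no rule gains more than $\Lambda\eps$. At each profile, add the gain of Player~1 from switching to $\quit$ and the gain of Player~2 from switching to $\quit$. This sum is:
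\begin{itemize}
\item $0$ if the profile is good or both players quit;
\item $1$ if exactly one player quits;
\item minus the sum of the payoffs, hence at least $1$, in all other cases.
\end{itemize}
Its expectation is at most $2\Lambda\eps$, which proves the first claim.

Now take a deviation rule of the game without quitting, and extend it by leaving quitting strategies unchanged. Its gain is $0$ whenever someone quits. On the remaining profiles that are not good, its gain is at least $-2K$. Let $\theta$ be its expected payoff conditioned on a good profile. Then $p\theta-2K\cdot2\Lambda\eps\le\Lambda\eps$, as required.
\end{proof}

\section{Balance with a Constant Gap is \PS-hard}\label{app:pspace}

\subsection{Testing conditional uniformity}

\begin{fact}[Expansion~\cite{GG81}]\label{fact:gg}
Let $h=(2-\sqrt3)/4$. For every $A\subseteq\mathbb Z_{2^m}^2$,
\[
\Big|A\cup\bigcup_{j=1}^4\pi_j(A)\Big|\ge\big(1+h(1-|A|/4^m)\big)|A| .
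\]
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:expander}]
For a permutation $\pi$, the size of $A\triangle\pi(A)$ is $2|\pi(A)\setminus A|$, and it is unchanged when $A$ is replaced by its complement $\bar A$. Fact~\ref{fact:gg} therefore gives
\[
\sum_j|A\triangle\pi_j(A)|\ge h\min(|A|,|\bar A|).
\]
Fix a value $w$ of $W$, and let $p(y)=\Pr[W=w,\,Y=y]$. Apply the last inequality to $A=\{y:p(y)>\theta\}$ and integrate over $\theta\ge0$. With $p^*$ a median of the values of $p$, we obtain
\[
\sum_j\sum_y|p(y)-p(\pi_j^{-1}(y))|\ge h\sum_y|p(y)-p^*| .
\]
The mean $\bar p$ of these values satisfies $\sum_y|\bar p-p^*|\le\sum_y|p(y)-p^*|$. Hence $\sum_y|p(y)-\bar p|\le2\sum_y|p(y)-p^*|$. Summing over $w$ proves the lemma, since $2/h<30$.
\end{proof}

\subsection{A no-signaling game}

\begin{fact}[Interactive proofs~\cite{LFKN92,Sha92}]
Every $\mathcal L\in\PS$ has a protocol of the following form, with $\tau$ and $q$ polynomial in the input length. In round $t=1,\dots,\tau$, the verifier sends a uniform string $r_t\in\{0,1\}^q$ and the prover replies with $m_t\in\{0,1\}^q$. The verifier then evaluates a polynomial-time predicate of the input and $(r,m)$. On inputs in $\mathcal L$ some prover is always accepted. On other inputs every prover is accepted with probability at most $1/2$.
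\end{fact}

By padding, we take $q$ even and $\tau$ a power of $4$.

In a two-prover game, a \emph{no-signaling strategy} assigns to each pair of questions a joint distribution on answers, such that the law of each prover's answer depends only on that prover's question. The \emph{no-signaling value} is the best winning probability of such a strategy.

\begin{fact}[Parallel repetition~\cite{Hol09}]\label{fact:rep}
There is a constant $c>0$ such that, if a two-prover game has no-signaling value at most $1-\theta$, then its $k$-fold parallel repetition has no-signaling value at most $(1-c\theta^2)^k$.
\end{fact}

Following~\cite{IKM09}, consider this game. Draw $r$ and $t\in\{1,\dots,\tau\}$ uniformly. The first prover gets $r$ and returns $m=(m_1,\dots,m_\tau)$. The second gets $(t,r_{\le t})$ and returns a list $m'$ of $t$ messages. They win if $(r,m)$ is accepted and $m'=m_{\le t}$. The next lemma is a variant of~\cite[Lemma~6]{IKM09}, and we include a proof.

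\begin{lemma}\label{lem:ns}
On inputs outside $\mathcal L$, the no-signaling value is at most $1-1/(4\tau+2)$.
\end{lemma}

\begin{proof}
Take a no-signaling strategy that loses with probability $\theta$. Let $\theta_t$ be the probability that $m'\ne m_{\le t}$ given the index $t$, so that $\sum_t\theta_t\le\tau\theta$. The law of $(r,m)$ does not depend on $t$.

Let $\val_t(r_{\le t},m_{\le t})$ be the best acceptance probability of a single prover from this partial transcript. Let $W_t(r_{\le t+1},m_{\le t})$ be the maximum of $\val_{t+1}$ over $m_{t+1}$. Then $\val_t$ is the average of $W_t$ over $r_{t+1}$.

Given an index $1\le t<\tau$, the string $r_{t+1}$ is uniform and independent of $(r_{\le t},m')$. So $W_t-\val_t$ has mean $0$ when evaluated with $m'$. It takes values in $[-1,1]$, so its mean is at most $2\theta_t$ when evaluated with $m_{\le t}$. For $t=0$ its mean is $0$. Since $\val_{t+1}\le W_t$, telescoping gives
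\[
1-\theta\le\E\,\val_\tau\le\val_0+2\tau\theta\le\tfrac12+2\tau\theta .\qedhere
\]
\end{proof}

By Fact~\ref{fact:rep}, some $k=O(\tau^2)$ repetitions have no-signaling value at most $1/2$ on inputs outside $\mathcal L$.

\subsection{The balance instance}

\begin{proof}[Proof of Proposition~\ref{prop:pspace}]
The states are all triples $(I,R,A)$. Here $I\in\{1,\dots,\tau\}^k$ lists the $k$ indices, $R$ lists the $k$ coin sequences, and $A$ lists the $k$ message sequences. Write $R_{\le I}$ and $A_{\le I}$ for the prefixes selected by $I$, and $R_{>I}$ for the remaining coins. Each of $I$, $R$ and $R_{>I}$ ranges over all bit strings of some even length. For $j=1,\dots,4$, we compare
\begin{enumerate}
\item[(a)] $(R,A,I)$ with $(R,A,\pi_j(I))$;
\item[(b)] $R$ with $\pi_j(R)$;
\item[(c)] $(I,R_{\le I},A_{\le I},R_{>I})$ with $(I,R_{\le I},A_{\le I},\pi_j(R_{>I}))$.
\end{enumerate}
The thirteenth pair compares the constant $1$ with the bit indicating that all $k$ transcripts are accepted.

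If the input is in $\mathcal L$, draw $I$ and $R$ uniformly and independently, and let $A$ list the replies of a prover who is always accepted. Then $A_{\le I}$ depends only on $I$ and $R_{\le I}$. Each $\pi_j$ preserves the uniform distribution, so this distribution is balanced.

Suppose the input is not in $\mathcal L$. Let $(I,R,A)$ have imbalance $\theta$, and put $\eta=30\theta$. Let $P(\cdot\mid R)$ be the conditional law of $A$ given $R$. Let $Q(\cdot\mid I,R_{\le I})$ be the conditional law of $A_{\le I}$ given $(I,R_{\le I})$. Choose them arbitrarily where they are undefined. Draw $I^*$ and $R^*$ uniformly and independently, and then draw $A^*\sim P(\cdot\mid R^*)$ and $A'\sim Q(\cdot\mid I^*,R^*_{\le I^*})$.

Lemma~\ref{lem:expander}, applied to (a) and to (b), gives
\begin{equation}\label{eq:ab}
\Delta\big((I,R,A),(I^*,R^*,A^*)\big)\le2\eta .
\end{equation}
Applied to (c), it shows that resampling $R_{>I}$ uniformly moves the law of $(I,R,A_{\le I})$ by at most $\eta$. The resampled triple arises from $(I,R_{\le I})$ by the same random map that produces $(I^*,R^*,A')$ from $(I^*,R^*_{\le I^*})$. By~\eqref{eq:ab}, these two inputs are at distance at most $2\eta$. Hence
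\[
\Delta\big((I,R,A_{\le I}),(I^*,R^*,A')\big)\le3\eta .
\]
Using~\eqref{eq:ab} once more,
\begin{equation}\label{eq:agree}
\Delta\big((I^*,R^*,A^*_{\le I^*}),(I^*,R^*,A')\big)\le5\eta .
\end{equation}

Now define a strategy for the repeated game. On questions $R$ and $(I,R_{\le I})$, answer with a coupling of $P(\cdot\mid R)$ and $Q(\cdot\mid I,R_{\le I})$ under which the prefixes agree as often as possible. On pairs of questions that are never asked together, use the product of $P$ and $Q$. The marginals are always $P$ and $Q$, so the strategy is no-signaling.

By~\eqref{eq:agree}, the answers disagree with probability at most $5\eta$. By the thirteenth pair and~\eqref{eq:ab}, some transcript is rejected with probability at most $\theta+2\eta$. The strategy loses with probability at least $1/2$, so $1/2\le8\eta=240\theta$.
\end{proof}

\section{Precision and Circuit Depth}\label{app:range}

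\subsection{The upper bound}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We may assume $\lambda\in[0,1]$. A \emph{test} is one of the functions
\[
\sigma\mapsto\lambda-\omega(\sigma),\qquad \sigma\mapsto u_i(\xi(\sigma_i),\sigma_{-i})-u_i(\sigma),
\]
where $\omega(\sigma)$ is the value of $\sigma$ and $\xi$ is a deviation rule for some player $i$. Tests take values in $[-1,1]$. Let $F(\mu)$ be the largest expectation of a test under $\mu$. In a positive instance, $F(\mu^*)\le0$ for some $\mu^*$. In a negative instance, $F(\mu)>\eps$ for all $\mu$.

We use multiplicative weights~\cite{AHK12}. Start with $w_1(\sigma)=1$ for all $\sigma\in\Sigma$. In round $t$, let $\mu_t$ be proportional to $w_t$, choose a test $g_t$ attaining $F(\mu_t)$, and set
\[
w_{t+1}(\sigma)=w_t(\sigma)\big(1-\eps g_t(\sigma)/2\big).
\]
Run $J=4N/\eps^2+1$ rounds, and accept if $F(\mu_t)\le\eps$ in some round. Negative instances are rejected.

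Suppose a positive instance is rejected. Every round multiplies the total weight by at most $1-\eps^2/2$, so $\ln w_{J+1}(\sigma)\le N-J\eps^2/2$ for all $\sigma$. On the other hand, $\ln(1-z)\ge-z-z^2$ for $|z|\le1/2$, and $\E_{\mu^*}g_t\le0$. Hence $\E_{\mu^*}\ln w_{J+1}\ge-J\eps^2/4$. Together these give $J\eps^2/4\le N$, a contradiction.

It remains to bound the depth. The payoffs of each profile are computable in polynomial time, and we compute them for all profiles in parallel, over a common denominator. An optimal rule $\xi$ is found by maximizing separately for each recommendation. After clearing denominators, the weights have $J\cdot N^{O(1)}\le2^{N^{O(1)}}$ bits. A round thus consists of a constant number of stages of products, iterated sums and maxima, on data of total size $2^{N^{O(1)}}$. These operations have logspace-uniform circuits of depth polylogarithmic in the size of the data. Each round therefore has polynomial-space uniform circuits of depth $N^{O(1)}$.
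\end{proof}

\subsection{The lower bound}

We use the main theorem of Goldwasser, Kalai and Rothblum. An earlier version, for alternating machines, is due to Fortnow and Lund~\cite{FL93}. As usual for space-bounded verifiers, coins and messages are read once, in order.

\begin{fact}[Space-bounded verifiers~\cite{GKR15}]\label{fact:gkr}
Suppose $\mathcal L$ is decided by $O(\log S)$-space uniform Boolean circuits of size $S(n)$ and depth $d(n)$. Then $\mathcal L$ has a public-coin interactive proof with perfect completeness and soundness error $1/2$, whose verifier uses time $n\cdot(d\log S)^{O(1)}$ and space $O(\log S)$.
\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:depth}]
Apply Fact~\ref{fact:gkr} with $S=2^{n^{O(1)}}$. We obtain a polynomial-space verifier that halts within $\tau\le T(n^{O(1)})$ steps. Add a clock $t(c)\in\{0,\dots,\tau\}$ to each configuration $c$. Configurations still have polynomial length. Each is \emph{accepting}, \emph{rejecting} or \emph{live}, where configurations that reach time $\tau$ without accepting count as rejecting. We may assume that the initial configuration $c_0$ is live.

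A live $c$ and a coin $a\in\{0,1\}$ determine a nonempty set of successors, with clock $t(c)+1$, from which the prover chooses. Define $\val(c)$ to be $1$ if $c$ is accepting and $0$ if it is rejecting. For live $c$, let it be the average over $a$ of the largest value of a successor. Since coins are public, $\val(c_0)$ is the best acceptance probability.

The states are the triples $(c,a,c')$ such that either $c$ is live and $c'$ is a successor for the coin $a$, or $c$ is accepting and $c'=c_0$. The first pair compares $(c,a)$ with $(c,1-a)$. The second compares $c$ with $c'$. All of this is described by circuits of polynomial size.

Suppose $\val(c_0)=1$. For every $c$ of value $1$ and every $a$, choose a state $(c,a,c')$ with $\val(c')=1$. With fair coins, these choices define a finite Markov chain. Draw $c$ from a stationary distribution and draw $a$ uniformly. The resulting state is balanced.

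Suppose $\val(c_0)\le1/2$. Put $\Phi(c)=\val(c)-t(c)/(4\tau)$, which lies in $[-1/4,1]$. For $c$ not rejecting, let $\Psi(c,a)$ be the maximum of $\Phi(c')$ over the states $(c,a,c')$. Then
\[
\tfrac12\big(\Psi(c,0)+\Psi(c,1)\big)\le\Phi(c)-\frac1{4\tau}.
\]
For live $c$ this is an equality. For accepting $c$ it holds because $\Phi(c)\ge3/4$ and $\Phi(c_0)\le1/2$. Take a random state, and let $\Delta_1,\Delta_2$ be the two terms of its imbalance. Then
\begin{align*}
\E\,\Phi(c)&\le\E\,\Phi(c')+\tfrac54\Delta_2\le\E\,\Psi(c,a)+\tfrac54\Delta_2\\
&\le\tfrac12\E\big[\Psi(c,a)+\Psi(c,1-a)\big]+\tfrac54(\Delta_1+\Delta_2)\\
&\le\E\,\Phi(c)-\frac1{4\tau}+\tfrac54(\Delta_1+\Delta_2).
\end{align*}
So the imbalance is at least $1/(5\tau)$, and $5\tau\le T(n^{O(1)})$.
\end{proof}

\section{Games of Depth Three and Two}\label{app:exact}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
The proof of Lemma~\ref{lem:quit} uses only that payoffs lie in $[-K,K]$, and that they sum to at most $-1$ on profiles that are not good. Both facts hold in $H'_\varphi$. In Lemma~\ref{lem:game}, only the arguments about audits change.

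For (i), use the same plan without $u'$. Given $\alpha$, the move $\audit(j,\ell')$ pays
\[
\Pr[w_j=\ell'\mid\alpha]-M\Pr[w_{j^*}=\ell'\mid\alpha]
=\Pr[w_j=\ell'\mid\alpha]-\sum_{i=1}^M\Pr[w_i=\ell'\mid\alpha]\le0 .
\]

For (ii), we must show that $\refu(\alpha,\beta)=0$ on the support of a $0$-stable plan. Take $(\alpha,\beta)$ in the support and $j\le M$, and put $\ell'=w_j(\beta)$. The move $\audit(j,\ell')$ is not profitable given $\alpha$, so
\[
M\Pr[\ell=\ell'\mid\alpha]\ge\Pr[w_j=\ell'\mid\alpha]>0 .
\]
Hence $\alpha$ occurs in the support together with a claim of $\ell'$. That profile is good, so $\alpha$ does not refute $\ell'$. This gives~\eqref{eq:three} with $\eta=0$, and the rest of the proof is unchanged.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Say that Player~1 owns the root. Up to equivalence, a strategy of Player~1 is a root action, followed by one more action if the next node also belongs to Player~1. Merging equivalent recommendations preserves equilibria and their values. So we may assume that Player~1 has $m\le N$ strategies.

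Write an NFCE as a mixture of its conditional distributions given the recommendation $\beta$ to Player~2. Each component satisfies the constraints of Player~2 on its own. The $m^2$ constraints of Player~1 and the value are linear in the mixture weights. By Carath\'eodory's theorem, a mixture of at most $m^2+2$ components preserves all these quantities.

Guess the corresponding strategies $\beta$. Since Player~2 moves at most once in each play, the constraints of Player~2 reduce to one linear inequality for each guessed $\beta$, information set and action. What remains is a linear program of polynomial size.
\end{proof}

\end{document}
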